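\documentclass[reqno, 11pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nfix}{\mathsf{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\prob}{\operatorname{Prob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[The order of points on subvarieties of tori]{The order of points on subvarieties of tori over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

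\begin{document}

\begin{abstract}
Poonen conjectured that a point on a subvariety of a torus over a finite field has order exponentially large in its degree, unless it lies on a translate of a subtorus inside the subvariety. Even for a line, the known bounds were only quadratic. We prove that the order grows faster than every power of the degree, for all subvarieties and uniformly in the field. We also show that the exponential bound fails for a surface. As consequences, the Manin--Mumford theorem for tori holds in characteristic~$p$ for points of almost every prime order, and the analogue of the Ailon--Rudnick conjecture for polynomials over a finite field holds for a set of exponents of positive density.
\end{abstract}

\maketitle

\section{Introduction}

Every point~$x$ of the torus~$\Gm^d$ over~$\Fbar_q$ has a finite order~$\ord(x)$. The Manin--Mumford theorem for complex tori~\cite{Laurent} therefore has no literal analogue over a finite field. A natural substitute compares the order of~$x$ with its \emph{degree}~$\deg(x)=[\F_q(x):\F_q]$. If~$\ord(x)=r$, then~$\deg(x)$ is the multiplicative order~$m_q(r)$ of~$q$ modulo~$r$, so
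\[
\deg(x)\le\ord(x)<q^{\deg(x)}.
\]
By a \emph{coset} we mean a translate of a subtorus of positive dimension. For a closed subvariety~$V\subset\Gm^d$ defined over~$\F_q$, not necessarily irreducible, let~$V^\circ$ be the set of points in~$V(\Fbar_q)$ that lie on no coset contained in~$V$. A conjecture of Poonen, recorded by Voloch~\cite{Voloch} for all semiabelian varieties, predicts that there is a constant~$c>0$ with
\begin{equation}\label{poonen}
\ord(x)\ge q^{c\deg(x)}
\end{equation}
for all~$x\in V^\circ$ other than the identity.

What is known is very far from this. For plane curves satisfying a mild condition, Voloch~\cite{Voloch} proves that a point of large degree~$n$ has either a first coordinate of order at least~$n^{2-\varepsilon}$ or a second coordinate of order at least~$\exp(\delta(\log n)^2)$. This gives the exponent~$2-\varepsilon$ for the order of the point. Stronger bounds hold for special points, such as those arising from Gauss periods~\cite{GS}. There are also results for a fixed variety over~$\Z$ reduced modulo most primes~\cite{CKSZ}, but these do not concern a fixed characteristic.

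Our starting point is an argument used by Miles and Ward~\cite[Sec.~2]{MW} to count periodic points of~$\Z^d$-actions such as Ledrappier's. In the present language it runs as follows. Let~$V\subset\Gm^2$ be a geometrically irreducible curve that is not a coset, and let~$x\in V$ have order~$r$. The vectors~$\chi\in\Z^2$ with~$x^\chi=1$ form a lattice of index~$r$, so Minkowski's theorem supplies a non-zero one of length~$O(\sqrt r)$. This short relation holds at only~$O(\sqrt r)$ points of~$V$, yet it holds on the whole Frobenius orbit of~$x$. Hence~$\ord(x)\gg\deg(x)^2$. In general this method can only be expected to give the exponent~$d/\dim V$, and we know of no earlier result with an exponent larger than~$2$ even for the line~$x_1+x_2=1$. Our main result gives every exponent.

\begin{theorem}\label{main_order}
Given~$d,D,A\ge1$, there is a constant~$N$ with the following property. If~$\F_q$ is any finite field and~$V\subset\Gm^d$ is defined by polynomials over~$\F_q$ of degree at most~$D$, then
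\[
\ord(x)>\deg(x)^A
\]
for every~$x\in V^\circ$ with~$\deg(x)\ge N$.
\end{theorem}

The bound~\eqref{poonen} itself turns out to be false. Example~\ref{product_example}, which is elementary but which we have not found in the literature, shows that it fails for a product of two lines. Indeed, no bound of the shape~$\exp(\deg(x)^c)$ can hold with~$c$ independent of~$V$. We do not decide whether~\eqref{poonen} holds for curves. Nor do we obtain an explicit value for~$N$, or treat abelian varieties.

For points of prime order, the proof recovers the conclusion of the Manin--Mumford theorem.

\begin{theorem}\label{main_prime}
Given~$d,D\ge1$ and~$\delta>0$, there is a constant~$N$ with the following property. Let~$V$ be as in Theorem~\ref{main_order}, and let~$\ell\ge N$ be a prime with~$\ell\nmid q$ and~$m_q(\ell)\ge\ell^\delta$. Then every point of order~$\ell$ on~$V$ lies in a subtorus contained in~$V$.
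\end{theorem}

For fixed~$q$ the hypothesis excludes very few primes. Those primes~$\ell\le Y$ with~$m_q(\ell)<\ell^\delta$ all divide~$\prod_{n<Y^\delta}(q^n-1)$, so
\begin{equation}\label{few_primes}
|\{\ell\le Y: m_q(\ell)<\ell^\delta\}|=O_q(Y^{2\delta}).
\end{equation}
The case of a hyperplane concerns vanishing sums of roots of unity.

\begin{corollary}\label{main_sums}
Fix~$q$,~$w\ge2$ and~$\varepsilon>0$. For all but~$O(Y^\varepsilon)$ primes~$\ell\le Y$, any~$w$ distinct~$\ell$-th roots of unity in~$\Fbar_q$ are linearly independent over~$\F_q$. For these primes, every non-zero cyclic code over~$\F_q$ of length~$\ell$ and dimension at most~$\ell-2$ has minimum distance greater than~$w$.
\end{corollary}

Kedlaya and Yekhanin~\cite{KY} studied such sums for~$q=2$ and odd~$w$ in connection with locally decodable codes. They showed that a vanishing sum of length~$w$ forces~$\ell\ge(m_2(\ell)/2)^{1+1/(w-2)}$. To deduce independence for almost all~$\ell$ in this way, one needs~$m_2(\ell)$ to be almost always larger than a constant multiple of~$\ell^{1-1/(w-1)}$. For~$w>3$ we know this only under the generalized Riemann hypothesis (see~\cite{EM}). Some primes must be excluded, since Mersenne primes admit vanishing sums of length three.

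Ailon and Rudnick~\cite{AR} conjectured that if~$a$ and~$b$ are multiplicatively independent integers with~$\gcd(a-1,b-1)=1$, then~$\gcd(a^n-1,b^n-1)=1$ infinitely often. They proved a strong form of this for complex polynomials. Over a finite field their argument breaks down, and Silverman~\cite{Silverman} showed that the degree of the common divisor can grow linearly in~$n$. The method of~\cite{MW} yields a small common divisor for many prime exponents. Theorem~\ref{main_order} allows us to deal with all exponents.

\begin{theorem}\label{main_gcd}
Let~$a,b\in\F_q[X]$ be non-constant and multiplicatively independent. Then the set of~$n\ge1$ with
\[
\gcd(a^n-1,b^n-1)=\gcd(a-1,b-1)
\]
has a natural density, and this density is positive.
\end{theorem}

The proof of Theorem~\ref{main_order} keeps the contest in~\cite{MW} between short multiplicative relations and a long Frobenius orbit. The difference is that the relations are sought among the conjugates of~$x$, rather than among its coordinates. These conjugates are the powers~$x^h$ with~$h$ in the group generated by~$q$ modulo~$r$. If~$r\le\deg(x)^A$, then a residue~$t$ in a suitable progression is a sum of~$k$ such elements~$h$ in many ways, where~$k$ depends only on~$A$. Two such sums give a relation of bounded length, and so copies of~$V$ may be glued along the common product~$x^t$. We show that gluing lowers the ratio of dimension to multiplicative rank by a definite amount, unless that ratio is~$1$. The new point is still made of~$r$-th roots of unity, so the same~$k$ serves when the step is repeated. The ratio cannot fall indefinitely, so it was~$1$ to begin with.

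The one deep input is Bourgain's estimate~\cite{Bourgain} for exponential sums over small subgroups. Treating Galois conjugates as powers goes back to the proofs of Ihara, Serre and Tate reported by Lang~\cite{Lang}, and is also the basis of~\cite{GS, Voloch}. Additive relations between Galois automorphisms drive Hrushovski's proof of the Manin--Mumford conjecture~\cite{Hrushovski}. The use of transcendence degree in an ultraproduct follows the style of Bays and Breuillard~\cite{BB}.

The paper is organised as follows. Section~\ref{sums_section} contains the estimates for sums of powers of~$q$, and Section~\ref{rank_section} carries out the gluing. In Section~\ref{order_section} we deduce Theorems~\ref{main_order} and~\ref{main_prime} and Corollary~\ref{main_sums}, and give the counterexample to~\eqref{poonen}. Section~\ref{applications_section} contains the proof of Theorem~\ref{main_gcd}, together with applications to the game Lights Out and to periodic points.

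\section{Sums of elements of a multiplicative subgroup}\label{sums_section}

Throughout this section~$A\ge1$ is fixed, and~$H$ is a subgroup of~$(\Z/r\Z)^\times$ of order~$n\ge2$, where~$r\le n^A$. For a divisor~$s$ of~$r$, put
\[
H_s=\{h\in H:h\equiv1\bmod s\}.
\]
The image of~$H$ modulo a large divisor of~$r$ may be very small. We begin by passing to a subgroup for which this does not matter.

\begin{lemma}\label{level_lemma}
There is a factorization~$r=sm$ with~$m\ge n^{1/2}$ such that
\[
[H_s:H_{sf}]\ge f^{1/(2A)}
\]
for every divisor~$f$ of~$m$.
\end{lemma}

\begin{proof}
Choose the divisor~$s$ to maximize~$s|H_s|^{2A}$. Comparing~$s$ with~$sf$ gives the bound on the index. Comparing~$s$ with~$1$ gives~$|H_s|^{2A}\ge n^{2A}/s\ge n^A$. Only~$m$ residues modulo~$r$ are congruent to~$1$ modulo~$s$, so~$m\ge|H_s|\ge n^{1/2}$.
\end{proof}

Fix such a factorization, and define~$u:H_s\to\Z/m\Z$ by~$h=1+su(h)$. Write~$\ee(y)=e^{2\pi iy}$, and for~$\alpha\in\Z/m\Z$ put
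\[
\varphi(\alpha)=\frac1{|H_s|}\sum_{h\in H_s}\ee\left(\frac{\alpha u(h)}m\right).
\]
Let~$|\alpha|$ denote the additive order of~$\alpha$. We need the main theorem of~\cite{Bourgain}, which for prime moduli is due to Bourgain, Glibichuk and Konyagin~\cite{BGK}.

\begin{theorem}[Bourgain]\label{bourgain_theorem}
For every~$\delta>0$ there exist~$\varepsilon>0$ and~$Q_0$ with the following property. If~$Q\ge Q_0$ is an integer,~$G$ is a subgroup of~$(\Z/Q\Z)^\times$ with~$|G|\ge Q^\delta$, and~$\gcd(a,Q)=1$, then
\[
\Bigl|\sum_{g\in G}\ee(ag/Q)\Bigr|\le Q^{-\varepsilon}|G|.
\]
\end{theorem}

\begin{lemma}\label{decay_lemma}
There is a constant~$\eta\in(0,1]$, depending only on~$A$, such that~$|\varphi(\alpha)|\le|\alpha|^{-\eta}$ for all~$\alpha\in\Z/m\Z$.
\end{lemma}

\begin{proof}
We may assume that~$f=|\alpha|>1$. Choose~$s_0\equiv s\bmod f$ with~$1\le s_0\le f$, and put~$Q=s_0f$, so~$f\le Q\le f^2$. Since
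\[
u(hh')=u(h)+u(h')+su(h)u(h'),
\]
the map~$\psi(h)=1+s_0u(h)$ is a homomorphism from~$H_s$ to~$(\Z/Q\Z)^\times$. Its kernel is~$H_{sf}$. By Lemma~\ref{level_lemma}, its image~$G$ has
\[
|G|\ge f^{1/(2A)}\ge Q^{1/(4A)}.
\]
Write~$\alpha/m\equiv a/f\bmod1$. Then~$a$ is coprime to~$f$, and after adding a multiple of~$f$ we may assume that it is coprime to~$Q$. Now
\[
\ee(a\psi(h)/Q)=\ee(a/Q)\,\ee(\alpha u(h)/m),
\]
so~$|\varphi(\alpha)|$ is the modulus of the mean of~$\ee(ag/Q)$ over~$G$. Theorem~\ref{bourgain_theorem} with~$\delta=1/(4A)$ gives~$|\varphi(\alpha)|\le f^{-\varepsilon}$ whenever~$f\ge Q_0$.

If~$1<f<Q_0$, then~$\varphi(\alpha)$ is the mean of a set of~$|G|\ge2$ distinct~$f$-th roots of unity. There are only finitely many such means, and each has modulus less than~$1$. A smaller exponent therefore covers these cases too.
\end{proof}

From now on let~$k=2+\lceil4/\eta\rceil$, which depends only on~$A$. The next lemma says that every residue is a sum of~$k$ values of~$u$, and that the summands typically satisfy no other given linear relation.

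\begin{lemma}\label{sums_lemma}
Let~$h_1,\dots,h_k$ be independent and uniformly distributed in~$H_s$, put~$u_j=u(h_j)$, and let~$b\in\Z/m\Z$.
\begin{enumerate}
\item\label{covering} We have~$\prob(u_1+\dots+u_k=b)\ge3/(4m)$.
\item\label{spreading} If~$v_1,\dots,v_{k-1},c\in\Z/m\Z$ and some~$v_j$ has order~$f$, then
\[
\prob\bigl(u_1v_1+\dots+u_{k-1}v_{k-1}=c\bigm| u_1+\dots+u_k=b\bigr)\le4f^{-\eta/3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
At most~$j$ elements of~$\Z/m\Z$ have order~$j$, so Lemma~\ref{decay_lemma} gives
\begin{equation}\label{moment}
\sum_{\alpha\ne0}|\varphi(\alpha)|^{k-2}\le\sum_{j\ge2}j^{-3}<\frac14.
\end{equation}
The probability in~(\ref{covering}) is~$m^{-1}\sum_\alpha\varphi(\alpha)^k\ee(-\alpha b/m)$, and the first claim follows.

For~(\ref{spreading}), suppose that~$|v_1|=f$. By Fourier inversion, the probability that both equations hold is at most
\[
\frac1{m^2}\sum_{\alpha,\beta}|\varphi(\alpha)|\prod_{j=1}^{k-1}|\varphi(\alpha+\beta v_j)|.
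\]
Since~$|\beta v_1|\le|\alpha|\,|\alpha+\beta v_1|$, we have
\[
|\varphi(\alpha)\varphi(\alpha+\beta v_1)|\le|\beta v_1|^{-\eta}.
\]
By~\eqref{moment} and the inequality between arithmetic and geometric means, the product of the other~$k-2$ factors has sum at most~$5/4$ over~$\alpha$. As~$\beta$ varies,~$\beta v_1$ is uniformly distributed in a cyclic group of order~$f$, in which at most~$f^{2/3}$ elements have order at most~$f^{1/3}$. The mean of~$|\beta v_1|^{-\eta}$ is therefore at most~$f^{-1/3}+f^{-\eta/3}\le2f^{-\eta/3}$. So both equations hold with probability at most~$\frac5{2m}f^{-\eta/3}$, and it remains to divide by the bound in~(\ref{covering}).
\end{proof}

\section{Multiplicative rank and transcendence degree}\label{rank_section}

In this section we consider a sequence of finite fields~$\F_{q_\nu}$ and integers~$r_\nu$ coprime to~$q_\nu$, such that~$n_\nu=m_{q_\nu}(r_\nu)$ satisfies
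\begin{equation}\label{sequence}
n_\nu\to\infty\quad\mbox{and}\quad r_\nu\le n_\nu^A.
\end{equation}
Apply Section~\ref{sums_section} to the group generated by~$q_\nu$ modulo~$r_\nu$. This gives factorizations~$r_\nu=s_\nu m_\nu$ with~$m_\nu\to\infty$, and subgroups~$H_{s_\nu}$. The constants~$\eta$ and~$k$ do not depend on~$\nu$. Write~$\mu_j$ for the group of~$j$-th roots of unity in~$\Fbar_{q_\nu}$.

Fix a non-principal ultrafilter on the indices~$\nu$, and let
\[
K,\quad K_0,\quad\mu,\quad\mathcal H,\quad B
\]
be the ultraproducts of
\[
\Fbar_{q_\nu},\quad\F_{q_\nu}(\mu_{s_\nu}),\quad\mu_{r_\nu},\quad H_{s_\nu},\quad\Z/m_\nu\Z
\]
respectively. Thus~$K_0\subset K$ are fields,~$\mu$ is a subgroup of~$K^\times$, and~$B$ is a ring. Write~$s=(s_\nu)$. The maps~$u$ combine to give a map~$u:\mathcal H\to B$ with~$h=1+su(h)$. Each~$h\in\mathcal H$ acts on~$\mu$ by~$a\mapsto a^h$. In each factor this action is induced by a power of Frobenius, so it extends to an automorphism of~$K$ that fixes~$K_0$ pointwise.

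Besides \L o\'s's theorem, we use only the standard property of \emph{saturation}. Call a subset of an ultraproduct \emph{internal} if it is an ultraproduct of subsets. Then a countable family of internal sets has a common point, provided that every finite subfamily does.

Choose generators~$\zeta_\nu$ of~$\mu_{r_\nu}$. The maps~$\zeta_\nu^j\mapsto j\bmod m_\nu$ define a homomorphism~$\pi:\mu\to B$. Its kernel is~$\{a\in\mu:a^s=1\}$, which lies in~$K_0$, and
\[
\pi(a^h)=h\pi(a)=\pi(a)+u(h)s\pi(a).
\]
Let~$E=B\otimes_\Z\Q$. Elements~$a_1,\dots,a_j$ of~$\mu$ have linearly independent images in~$E$ if and only if~$a_1^s,\dots,a_j^s$ are multiplicatively independent. For a finitely generated subgroup~$\Gamma\subset\mu$, let~$E(\Gamma)$ be the subspace of~$E$ spanned by~$\pi(\Gamma)$, and put
\[
\rho(\Gamma)=\dim_\Q E(\Gamma),\qquad\tau(\Gamma)=\operatorname{trdeg}\bigl(K_0(\Gamma)/K_0\bigr).
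\]
An element of~$\mu$ with zero image in~$E$ has a power in~$K_0$, so~$\tau(\Gamma)\le\rho(\Gamma)$. The reverse inequality is the heart of the paper.

\begin{theorem}\label{rank_theorem}
For every finitely generated subgroup~$\Gamma\subset\mu$ we have~$\tau(\Gamma)=\rho(\Gamma)$.
\end{theorem}

The proof needs three lemmas.

\begin{lemma}\label{dense_lemma}
Suppose that~$a_1,\dots,a_j\in\mu$ have linearly independent images in~$E$. If~$c\in\Z$ and~$f\in K[X_1,\dots,X_j]$ is non-zero, then
\[
f(a_1^{c+sb},\dots,a_j^{c+sb})\ne0
\]
for some integer~$b\ge0$.
\end{lemma}

\begin{proof}
Distinct monomials take distinct values at~$(a_1^s,\dots,a_j^s)$. As a function of~$b$, the expression is therefore a non-trivial linear combination of distinct geometric progressions. It cannot vanish for all~$b$, by the Vandermonde determinant.
\end{proof}

\begin{lemma}\label{independence_lemma}
Let~$P\subset E$ be a finite-dimensional subspace on which multiplication by~$s$ is injective, let~$b\in B$, and let~$J\ge1$. Then there are elements~$h_{ij}\in\mathcal H$, for~$1\le i\le J$ and~$1\le j\le k$, such that
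\[
u(h_{i1})+\dots+u(h_{ik})=b
\]
for each~$i$, and the sum of the subspaces~$h_{ij}P$ with~$1\le i\le J$ and~$1\le j\le k-1$ is direct.
\end{lemma}

\begin{proof}
We choose the rows one at a time. Let~$W\subset E$ be the sum of the subspaces arising from the earlier rows. We need~$h_1,\dots,h_k\in\mathcal H$ with~$\sum_ju(h_j)=b$ such that~$\sum_{j<k}h_jw_j\notin W$ for all non-zero~$(w_j)\in P^{k-1}$.

Lift bases of~$P$ and~$W$ to~$B$, after scaling, and let~$P_0$ and~$W_0$ be the subgroups that the lifts generate. On clearing denominators and torsion, we see that it is enough to avoid the countably many equations
\[
\sum_{j<k}h_jw_j=c,\qquad 0\ne(w_j)\in P_0^{k-1},\quad c\in W_0.
\]
Such an equation may be written as
\[
\sum_{j<k}u(h_j)\,sw_j=c-\sum_{j<k}w_j.
\]
By the hypothesis on~$P$, some~$sw_j$ has infinite order in~$B$, so the order of its~$\nu$-th component tends to infinity along the ultrafilter. By Lemma~\ref{sums_lemma}, the equation~$\sum_ju(h_j)=b$ has solutions in each factor, and the proportion of them that satisfy the displayed equation tends to zero along the ultrafilter. Hence any finite number of the equations can be avoided at once, and saturation completes the proof.
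\end{proof}

Multiplication by~$s$ may have a kernel on~$E(\Gamma)$. This reflects a unipotent part of the Galois action, as occurs when~$r_\nu$ is the square of a prime. In these directions the Galois orbits are translates of subgroups, and the next lemma deals with them directly.

\begin{lemma}\label{unipotent_lemma}
Let~$\Gamma\subset\mu$ be finitely generated, and let~$\sigma$ be the dimension of the kernel of multiplication by~$s$ on~$E(\Gamma)$. Then there is a field~$K_1$ of transcendence degree~$\sigma$ over~$K_0$ such that~$K_1\subset K_0(\Gamma^h)$ for all~$h\in\mathcal H$.
\end{lemma}

\begin{proof}
Choose~$a_1,\dots,a_\sigma\in\Gamma$ whose images form a basis for the kernel. After replacing them by powers, we have~$s\pi(a_j)=0$ in~$B$, that is,~$a_j^{s^2}=1$. Then~$\pi(a_j^h)=\pi(a_j)$, so~$a_j^h/a_j\in K_0$. Hence~$K_1=K_0(a_1,\dots,a_\sigma)$ lies in every~$K_0(\Gamma^h)$.

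Given an integer~$b$, Lemma~\ref{sums_lemma}(\ref{covering}) provides~$h_1,\dots,h_k\in\mathcal H$ for which the values~$u(h_i)$ sum to~$b$. Their product~$h$ is congruent to~$1+sb$ modulo~$s^2$, so~$a_j^h=a_j^{1+sb}$ for every~$j$. A polynomial over~$K_0$ that vanishes at~$(a_j)$ therefore vanishes at~$(a_j^{1+sb})$ for all integers~$b$, and is zero by Lemma~\ref{dense_lemma}. Thus~$a_1,\dots,a_\sigma$ are algebraically independent over~$K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rank_theorem}]
Let~$\kappa\in[0,1]$ be the infimum of~$\tau(\Gamma)/\rho(\Gamma)$ over all finitely generated subgroups~$\Gamma\subset\mu$ with~$\rho(\Gamma)>0$. We must show that~$\kappa=1$.

Fix one such group~$\Gamma$, write~$\rho=\rho(\Gamma)$ and~$\tau=\tau(\Gamma)$, and let~$\sigma$ be as in Lemma~\ref{unipotent_lemma}. Let~$P$ be a complement in~$E(\Gamma)$ to the kernel of~$s$, so that~$\dim P=\rho-\sigma$. We build two larger groups from conjugates of~$\Gamma$ and apply the definition of~$\kappa$ to each.

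For the first, take elements~$h_{ij}$ as in Lemma~\ref{independence_lemma}, with any value of~$b$. Let~$\Gamma'$ be generated by the groups~$\Gamma^{h_{i1}}$ for~$1\le i\le J$. Then~$\rho(\Gamma')\ge J(\rho-\sigma)$. Each field~$K_0(\Gamma^h)$ is isomorphic to~$K_0(\Gamma)$ over~$K_0$, and so has transcendence degree~$\tau-\sigma$ over~$K_1$. Hence
\[
\kappa J(\rho-\sigma)\le\tau(\Gamma')\le\sigma+J(\tau-\sigma).
\]
Letting~$J\to\infty$ gives
\begin{equation}\label{first_inequality}
\kappa(\rho-\sigma)\le\tau-\sigma.
\end{equation}

For the second, choose a countable subfield~$L\subset K_0$ such that~$L(\Gamma)$ has transcendence degree~$\tau$ over~$L$. Such a field is generated by the coefficients of finitely many relations among the generators of~$\Gamma$. Choose~$a_1,\dots,a_\rho\in\Gamma$ with linearly independent images in~$E$. For a non-zero polynomial~$f$ over~$L$, the set
\[
\{b\in B:f(a_1^{k+sb},\dots,a_\rho^{k+sb})\ne0\}
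\]
is internal. Finitely many of these sets have a common point, by Lemma~\ref{dense_lemma} applied to the product of the polynomials. By saturation there is some~$b\in B$ in all of them. Putting~$t=k+sb$, we see that~$L(\Gamma^t)$ has transcendence degree at least~$\rho$ over~$L$.

Apply Lemma~\ref{independence_lemma} with this~$b$, so that
\[
h_{i1}+\dots+h_{ik}=t
\]
for each~$i$. Let~$\Gamma_i$ be generated by~$\Gamma^{h_{i1}},\dots,\Gamma^{h_{ik}}$, and let~$\Gamma''$ be generated by~$\Gamma_1,\dots,\Gamma_J$. Then~$\rho(\Gamma'')\ge J(k-1)(\rho-\sigma)$. On the other hand,~$a^t=\prod_ja^{h_{ij}}$ for~$a\in\Gamma$, so every~$\Gamma_i$ contains~$\Gamma^t$. The field~$L(\Gamma_i)$ has transcendence degree at most~$k\tau$ over~$L$, and hence at most~$k\tau-\rho$ over~$L(\Gamma^t)$. Suppose that~$\Gamma$ has~$g$ generators. Transcendence degree does not increase when~$L$ is enlarged to~$K_0$, so
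\[
\kappa J(k-1)(\rho-\sigma)\le\tau(\Gamma'')\le g+J(k\tau-\rho).
\]
Letting~$J\to\infty$ gives
\begin{equation}\label{second_inequality}
\kappa(k-1)(\rho-\sigma)\le k\tau-\rho.
\end{equation}

Now put~$\theta=\tau-\kappa\rho\ge0$. The inequalities~\eqref{first_inequality} and~\eqref{second_inequality} become
\[
(1-\kappa)\sigma\le\theta\quad\mbox{and}\quad(1-\kappa)\rho\le k\theta+\kappa(k-1)\sigma.
\]
Multiplying the second by~$1-\kappa$ and using the first gives~$(1-\kappa)^2\rho\le2k\theta$. That is,
\[
\frac{\tau(\Gamma)}{\rho(\Gamma)}\ge\kappa+\frac{(1-\kappa)^2}{2k}.
\]
Since~$k$ does not depend on~$\Gamma$, taking the infimum shows that~$\kappa=1$.
\end{proof}

\section{Points of small order}\label{order_section}

We now return to finite fields. The first two theorems of the introduction are both contained in the following statement.

\begin{proposition}\label{coset_proposition}
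Given~$d,D,A\ge1$, there is a constant~$N$ with the following property. Let~$V\subset\Gm^d$ be defined by polynomials over~$\F_q$ of degree at most~$D$, and let~$x\in V(\Fbar_q)$ have~$\deg(x)\ge N$ and~$\ord(x)\le\deg(x)^A$. Then there is a subtorus~$T$ of positive dimension with~$xT\subset V$. If~$\ord(x)$ is prime, then~$T$ may be chosen to contain~$x$.
\end{proposition}

\begin{proof}
Suppose not, and take counterexamples~$(q_\nu,V_\nu,x_\nu)$ with~$\deg(x_\nu)\to\infty$. The orders~$r_\nu=\ord(x_\nu)$ satisfy~\eqref{sequence}, so we may use the notation of Section~\ref{rank_section}. Let~$x=(x_\nu)\in\mu^d$, and let~$\Gamma$ be the group generated by its coordinates. The point~$x_\nu^{s_\nu}$ has order~$m_\nu$, which tends to infinity. Hence~$\rho=\rho(\Gamma)\ge1$.

The vectors~$\chi\in\Z^d$ for which~$x^\chi$ has zero image in~$E$ form a primitive sublattice of rank~$d-\rho$. After a change of coordinates in~$\mathrm{GL}_d(\Z)$, we may therefore write~$x=(y,z)\in\mu^\rho\times\mu^{d-\rho}$, where the coordinates of~$z$ have zero image in~$E$. These coordinates are algebraic over~$K_0$. By Theorem~\ref{rank_theorem}, the coordinates of~$y$ are algebraically independent over~$K_0$, and hence over~$K_0(z)$. So a Laurent polynomial over~$K_0$ that vanishes at~$x$ vanishes identically on~$xT$, where~$T=\Gm^\rho\times\{1\}$.

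The polynomials of degree at most~$D$ form a space of bounded dimension, so each~$V_\nu$ is defined by a bounded number of them. Their ultraproducts are polynomials over~$K_0$ that vanish at~$x$, and therefore on~$xT$. This amounts to the vanishing of finitely many coefficients. By \L o\'s's theorem,~$x_\nu T\subset V_\nu$ for almost all~$\nu$ in the sense of the ultrafilter.

Suppose in addition that~$r_\nu$ is prime for almost all~$\nu$. Since~$m_\nu>1$, we then have~$s_\nu=1$, so~$\pi$ is injective and~$z$ has finite order. The order of~$z_\nu$ is thus bounded and divides the prime~$r_\nu$, which tends to infinity. Hence~$z_\nu=1$ and~$x_\nu\in T$ for almost all~$\nu$. In either case we have contradicted the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main_order} and~\ref{main_prime}]
Theorem~\ref{main_order} is the first assertion of Proposition~\ref{coset_proposition}. A point of order~$\ell$ has degree~$m_q(\ell)$, so Theorem~\ref{main_prime} follows from the second assertion with~$A=\max\{1,1/\delta\}$.
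\end{proof}

\begin{proof}[Proof of Corollary~\ref{main_sums}]
By~\eqref{few_primes}, we may assume that~$\ell$ is large and~$m_q(\ell)\ge\ell^{\varepsilon/2}$. Suppose that~$c_1\xi_1+\dots+c_w\xi_w=0$, where the~$\xi_j$ are distinct~$\ell$-th roots of unity and~$c_j\in\F_q$. By Theorem~\ref{main_prime}, the point~$(\xi_1,\dots,\xi_w)$ lies in a subtorus~$T$ on which~$c_1X_1+\dots+c_wX_w$ vanishes. The characters~$X_j$ are distinct on~$T$, because they take distinct values at this point. They are therefore linearly independent, and every~$c_j$ is zero.

The generator polynomial of a cyclic code of length~$\ell$ and dimension at most~$\ell-2$ vanishes at a primitive~$\ell$-th root of unity~$\xi$. A non-zero word of weight at most~$w$ would give a linear relation among at most~$w$ distinct powers of~$\xi$.
\end{proof}

\begin{example}[The exponential bound fails for products]\label{product_example}
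Let~$C\subset\Gm^2$ be the line~$x_1+x_2=1$, and let~$V=C^j\subset\Gm^{2j}$ with~$j\ge2$. A coset in~$V$ would project onto a coset in one of the factors, and~$C$ contains none. So~$V^\circ=V(\Fbar_q)$.

For~$n\ge1$, the integers~$n_i=1+i\,j!\,n$ with~$1\le i\le j$ are pairwise coprime. Choose~$a_i\in\Fbar_q$ of degree~$n_i$, and put
\[
x=(a_1,1-a_1,\dots,a_j,1-a_j)\in V.
\]
Then~$\deg(x)=n_1\cdots n_j$, while~$\ord(x)<q^{n_1+\dots+n_j}$. As~$n\to\infty$ we have
\[
\log\ord(x)=O\bigl(\deg(x)^{1/j}\bigr).
\]
Thus~\eqref{poonen} fails already for the surface~$C\times C$.
\end{example}

\section{Common divisors and periodic points}\label{applications_section}

Theorem~\ref{main_order} shows that the orders of points of~$V^\circ$ form a thin set of integers. To make this precise we need a bound for Carmichael's function~$\lambda$, due to Friedlander, Pomerance and Shparlinski~\cite[Th.~5]{FPS}. If~$Y$ is large and~$\Delta\ge(\log\log Y)^3$, then at most~$Y\exp(-0.69(\Delta\log\Delta)^{1/3})$ integers~$t\le Y$ have~$\lambda(t)\le te^{-\Delta}$. Taking~$\Delta=\frac16\log Y$ and summing over dyadic intervals gives
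\begin{equation}\label{carmichael}
\sum_{\lambda(t)\le t^{4/5}}\frac1t<\infty.
\end{equation}
The comparison between~$m_q$ and~$\lambda$ in the next proof is a familiar one; see~\cite{KP}.

\begin{proposition}\label{reciprocal_proposition}
Let~$V\subset\Gm^d$ be a closed subvariety defined over~$\F_q$. Then the sum of~$1/r$, taken over the integers~$r$ that occur as the order of a point of~$V^\circ$, converges.
\end{proposition}

\begin{proof}
There are only finitely many points of bounded degree. By Theorem~\ref{main_order} with~$A=10$, it is therefore enough to bound the sum of~$1/r$ over all~$r$ coprime to~$q$ with~$m_q(r)\le r^{1/10}$.

Call a prime~$\ell\nmid q$ \emph{deficient} if~$m_q(\ell)<\ell^{1/3}$. Write~$r=r_1r_2$, where~$r_2$ is the product of the primes that divide~$r$ exactly once and are not deficient. Each prime factor of~$r_1$ is deficient or repeated. By~\eqref{few_primes} and an Euler product, the sum of~$r_1^{-3/4}$ over all integers with this property converges. The integers~$r$ with~$r_2<r_1^3$ therefore contribute at most~$\sum r_1^{-1}(1+3\log r_1)$, which is finite.

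For the remaining integers we have~$r\le r_2^{4/3}$. The product of a list of integers, divided by their least common multiple, does not increase when the integers are replaced by divisors. Since~$m_q(\ell)$ divides~$\ell-1$, it follows that
\[
r_2^{2/15}\ge m_q(r)\ge\lcm\{m_q(\ell):\ell\mid r_2\}\ge\lambda(r_2)\prod_{\ell\mid r_2}\frac{m_q(\ell)}{\ell-1}\ge\lambda(r_2)\,r_2^{-2/3}.
\]
Hence~$\lambda(r_2)\le r_2^{4/5}$. These integers contribute at most the product of~$\sum r_1^{-1}$ and the sum in~\eqref{carmichael}.
\end{proof}

We combine this with a classical fact about sets of multiples (see~\cite{Hall}). Let~$\mathcal B$ be a set of integers greater than~$1$ with~$\sum_{r\in\mathcal B}1/r<\infty$. Then the integers divisible by no element of~$\mathcal B$ have a natural density, which is at least~$\prod_{r\in\mathcal B}(1-1/r)>0$. For finite~$\mathcal B$ this is the Heilbronn--Rohrbach inequality, and the general case follows by truncating the convergent sum.

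\begin{proof}[Proof of Theorem~\ref{main_gcd}]
Let~$V\subset\Gm^2$ be the Zariski closure of the set of points~$(a(t),b(t))$, where~$t\in\Fbar_q$ and~$a(t)b(t)\ne0$. This is a geometrically irreducible curve defined over~$\F_q$. If it were a coset, then some non-trivial monomial in~$a$ and~$b$ would be constant, and hence a root of unity. This is impossible, so~$V^\circ=V(\Fbar_q)$.

Let~$\mathcal B$ consist of the orders greater than~$1$ of the points~$(a(t),b(t))$, together with the characteristic~$p$ if~$\gcd(a-1,b-1)\ne1$. An element~$t$ is a common zero of~$a^n-1$ and~$b^n-1$ exactly when the order of~$(a(t),b(t))$ divides~$n$. At a common zero of~$a-1$ and~$b-1$, passing to~$n$-th powers multiplies both multiplicities by the largest power of~$p$ dividing~$n$. So the two greatest common divisors agree if and only if~$n$ is divisible by no element of~$\mathcal B$. The result now follows from Proposition~\ref{reciprocal_proposition}.
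\end{proof}

\begin{example}[Lights Out]
Every position of this game on an~$n\times n$ board can be solved if and only if the matrix~$I+U\otimes I+I\otimes U$ is invertible over~$\F_2$, where~$U$ is the adjacency matrix of a path with~$n$ vertices (see~\cite{HMP}). We claim that the set of such~$n$ has a positive natural density.

The characteristic polynomial of~$U$ is~$f_{n+1}$, where~$f_0=0$,~$f_1=1$ and~$f_{j+1}=Xf_j+f_{j-1}$. By induction,~$(y+y^{-1})f_j(y+y^{-1})=y^j+y^{-j}$ and~$f_j(0)\equiv j\bmod2$. So the eigenvalues of~$U$ are the elements~$y+y^{-1}$ with~$y^{n+1}=1$ and~$y\ne1$, together with~$0$ when~$n+1$ is even. The matrix is singular exactly when two eigenvalues sum to~$1$. This happens if and only if~$n+1$ is a multiple of~$6$, or of the order of a point with~$y_1,y_2\ne1$ on the curve
\[
y_1+y_1^{-1}+y_2+y_2^{-1}=1.
\]
The substitution~$(y_1,y_2)=(c_1X^i,c_2X^j)$ with~$(i,j)\ne(0,0)$ never gives an identity, so the curve contains no coset. The claim follows from Proposition~\ref{reciprocal_proposition} as before.
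\end{example}

Finally, we return to the setting of~\cite{MW}. Let~$\alpha$ be a~$\Z^d$-action by automorphisms of a compact zero-dimensional abelian group, whose dual module~$M$ over~$\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$ is Noetherian. Let~$\nfix_\alpha(\Lambda)$ be the number of points fixed by a subgroup~$\Lambda\subset\Z^d$ of finite index. Each associated prime~$\mathfrak p$ of~$M$ contains a rational prime~$p$, and so defines a variety~$V(\mathfrak p)\subset\Gm^d$ over~$\F_p$.

\begin{corollary}\label{periodic_corollary}
Suppose that no~$V(\mathfrak p)$ contains a subtorus of positive dimension, and let~$\varepsilon>0$. Then for all but~$O(Y^\varepsilon)$ primes~$\ell\le Y$, every subgroup~$\Lambda$ of index~$\ell$ has~$\nfix_\alpha(\Lambda)=\nfix_\alpha(\Z^d)$.
\end{corollary}

\begin{proof}
By duality,~$\nfix_\alpha(\Lambda)$ is the order of the quotient~$M_\Lambda$ of~$M$ by the ideal generated by~$u^{\mathbf n}-1$ for~$\mathbf n\in\Lambda$. The module~$M$ is annihilated by a positive integer, so all but finitely many~$\ell$ are invertible on~$M$. For these~$\ell$ we have~$M_\Lambda\cong M_{\Z^d}\oplus M'$, where~$M'$ is annihilated by the sum of the elements of~$\Z^d/\Lambda$. If~$M'\ne0$, then a maximal ideal in its support contains an associated prime~$\mathfrak p$ of~$M$. It determines a non-trivial character of~$\Z^d/\Lambda$, and hence a point of order~$\ell$ on~$V(\mathfrak p)$. By Theorem~\ref{main_prime} and~\eqref{few_primes}, this is possible for only~$O(Y^\varepsilon)$ primes~$\ell\le Y$.
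\end{proof}

The hypothesis holds for mixing actions of entropy rank one with~$d\ge2$, since each~$V(\mathfrak p)$ is then an irreducible curve lying in no proper algebraic subgroup. For these actions, Miles and Ward~\cite[Th.~1.3]{MW} show that~$\nfix_\alpha(\Lambda)$ is bounded when the index runs over a set of primes of positive density, and of density one if~$d\ge3$. Corollary~\ref{periodic_corollary} gives the exact value outside a far smaller set of primes, and places no restriction on the entropy rank.

\end{document}
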